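# The isomorphism problem for generalized Baumslag–Solitar groups is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm decides whether two finite graphs of infinite cyclic groups have isomorphic fundamental groups. This remains true for graphs with one vertex, a fixed number of edges and a fixed set of primes dividing the labels, and with one of the two groups fixed. More strongly, every computably enumerable equivalence relation reduces to isomorphism of such groups. The same holds for quadratic Baumslag–Solitar groups given by their JSJ decompositions.

## 1. Introduction

A *generalized Baumslag–Solitar (GBS) group* is the fundamental group of a finite graph of groups whose vertex and edge groups are all infinite cyclic. It is described by a *labelled graph*: a finite connected graph with a nonzero integer at each end of each edge. The isomorphism problem asks for an algorithm deciding whether two labelled graphs define isomorphic groups.

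### Previous results

Algorithms are known in a number of special cases.

- Forester [F3] treated groups with no integral moduli other than ±1.
- Levitt [L] treated groups whose outer automorphism group has no nonabelian free subgroup.
- Clay and Forester [CF] treated graphs of first Betti number at most one, and graphs without mobile edges. Dudkin [D] treated graphs with one mobile edge.
- Ascari, Casals-Ruiz and Kazachkov treated controlled one-vertex graphs [ACK1], and graphs with one quasi-conjugacy class and full-support gaps [ACK2, ACK3].
- Ascari and Caraceni [AC] deduced decidability with high probability for random graphs with many edges. Their paper of July 2026 records the general problem as open.

The paper [ACK1] also bounds the number of vertices and edges needed in a sequence of moves between graphs with isomorphic groups. A computable bound on the labels in such sequences would solve the general problem. Our result shows that there is no such bound.

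### New results

**Theorem A.** *Let $E$ be a computably enumerable (c.e.) equivalence relation on $\mathbb N$. There are an integer $N$, a finite set of primes, and a computable sequence of presentations*
$$G_k=\langle a,t_1,\dots,t_N\mid t_i\,a^{m_i(k)}\,t_i^{-1}=a^{m_i'(k)},\ 1\le i\le N\rangle ,$$
*whose exponents are nonempty products of those primes, such that $G_k\cong G_l$ if and only if $k\,E\,l$.*

**Corollary B.**

1. *There is a GBS group $G$ such that no algorithm decides whether a given labelled graph defines a group isomorphic to $G$.*
2. *There is an algorithm turning each finite group presentation into a labelled graph, so that two presentations define isomorphic groups if and only if their labelled graphs do.*

A *quadratic Baumslag–Solitar (QBS) graph*, in the sense of Alonso [A], may also have quadratically hanging surface vertices.

**Theorem C.** *Fix $g\ge1$ and a c.e. equivalence relation $E$. There is a computable sequence of QBS graphs, each with one cyclic vertex and one surface vertex of genus $g$, whose groups satisfy $H_k\cong H_l$ if and only if $k\,E\,l$. Each of these graphs is a Rips–Sela JSJ decomposition of its group.*

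### Method and credits

The starting point is the principle of Forester [F2] that the defining graph is a JSJ decomposition, so that the abstract group remembers the graph up to moves. Alonso [A] extends the JSJ property to QBS graphs, and we use his theorem for Theorem C. In our examples, a fixed subgraph imposes a congruence on labels, and $n$ further edges move relative to it.

We also use ideas from [ACK1, ACK2]: labels are points on which a monoid of primes acts, edges are stratified by quasi-conjugacy classes, slides act as Nielsen moves, and redundant vertices can be eliminated. We prove the versions we need.

The new ingredient is an equality test. The moving edges carry vectors that always form a basis of $\mathbb Z^n$. Certain labels can change only while some edge carries a particular vector, which must therefore be primitive. If that vector lies on a coordinate axis, its coordinate must be ±1. This is enough to simulate a counter machine.

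Theorem A relies on three published results.

- **Forester** ([F1, F2]; see [CF, §2.2]). If two labelled graphs define the same group, other than $\mathbb Z$, $\mathbb Z^2$ or the Klein bottle group, then they are related by a finite sequence of collapses, expansions and sign changes. A *collapse* applies to an edge with label $1$ at a vertex $v$ and label $m$ at a vertex $u\ne v$. It deletes the edge, merges $v$ into $u$, and multiplies the other labels at $v$ by $m$. An *expansion* is the inverse move.
- **Rédei** [R]. Every congruence on a finitely generated commutative monoid is finitely generated.
- **Minsky** [M]. Every computable function is computed by a register machine whose instructions are "increment a register" and "decrement a register if it is nonzero, otherwise branch".

## 2. Exchange systems

An *exchange system* consists of $n\ge2$ *slots* $1,\dots,n$, even integers $h_1,\dots,h_n$, and subgroups $D_{ij}=D_{ji}\le\mathbb Z^2$ for $i\neq j$. A *state* is a tuple $z=(z_1,\dots,z_n)\in(\mathbb Z^2)^n$. An *exchange* replaces $(z_i,z_j)$ by $(z_i-d,\ z_j+d)$, provided that for some integer $\nu$
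$$d\in D_{ij},\qquad z_i-d-z_j=(0,\nu),\qquad \gcd(\nu,\,h_i-h_j)=1. \tag{1}$$
The reverse of an exchange is an exchange, with $-d$ and the same $\nu$. Write $z\sim z'$ if the two states are related by a sequence of exchanges.

Sections 3 and 4 prove the following.

**Theorem 2.1.** *For each exchange system there is a computable map $z\mapsto\Gamma(z)$ to one-vertex labelled graphs, whose groups $G(z)$ satisfy*
$$G(z)\cong G(z')\iff z\sim z'.$$
*The number of edges is independent of $z$. All labels exceed $1$ and are products of primes from a fixed finite set.*

In this section we show that exchange systems can compute.

A *counter automaton* has finitely many control states, finitely many counters $c_\ell$ with values in $\mathbb Z$, and finitely many transitions $q\to q'$. Each transition is labelled "add $\beta$ to $c_\ell$" or "test $c_\ell=0$". A *configuration* $(q,c)$ consists of a control state and a vector of counter values. Two configurations are *connected* if one can be reached from the other using transitions in either direction.

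**Lemma 2.2.** *For each c.e. equivalence relation $E$ there are a counter automaton and a computable sequence of configurations $\gamma_k$ such that $\gamma_k$ is connected to $\gamma_l$ if and only if $k\,E\,l$.*

*Proof.* Let $E_s$ be the equivalence relation generated by the first $s$ pairs in an enumeration of $E$. Let $f(k,s)$ be the least element of the $E_s$-class of $k$. The function $f$ is computable.

Take a register machine which, started in state $q_0$ with registers $(k,s,0,\dots,0)$, next returns to $q_0$ with registers $(f(k,s),s+1,0,\dots,0)$. The run from $(k,0,\dots,0)$ then returns to $q_0$ with first two registers $(f(k,s),s+1)$, for $s=0,1,2,\dots$ in turn. Hence the runs from $k$ and from $l$ meet if and only if $k\,E\,l$.

Following Minsky, encode the register contents as the exponents of $2,3,5,\dots$ in one integer. An increment becomes $(q,u)\mapsto(q',pu)$ for a prime $p$. A conditional decrement becomes $(q,pu)\mapsto(q',u)$ together with $(q,pu+r)\mapsto(q'',pu+r)$ for $0<r<p$. We obtain finitely many rules
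$$\rho:\ (q,Au+r)\longmapsto(q',Bu+r')\qquad(u\in\mathbb Z),$$
with $A,B\ge1$ and with disjoint domains. By inserting extra states with rules $(\hat q,u)\mapsto(q,u)$, we may assume $q\ne q'$ in every rule.

The rules define a partial function. So two pairs are related by rules used in either direction exactly when their forward orbits meet. For $(q_0,2^k)$ and $(q_0,2^l)$, this happens exactly when $k\,E\,l$.

The automaton has a control state $q$ and a counter $c_q$ for each machine state $q$. For each rule $\rho$, add two control states and the transitions
$$q\xrightarrow{\ c_{q'}=0\ }\rho_1\xrightarrow{\ +(-r,\,r')\ }\rho_2\xrightarrow{\ c_q=0\ }q',\qquad \rho_2\xrightarrow{\ +(-A,\,B)\ }\rho_2 .$$
The vectors are added to $(c_q,c_{q'})$, in two steps through a private intermediate state. Identify $(q,x)$ with the configuration that has control state $q$, counter $c_q=x$, and all other counters zero.

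Follow a chain of transitions from such a configuration until the control is next a machine state. The chain stays in the part belonging to one rule $\rho$.

Suppose it enters from $(q,x)$. The attainable values of $(c_q,c_{q'})$ are $(x-Au,\,Bu)$ at $\rho_1$ and $(x-Au-r,\,Bu+r')$ at $\rho_2$, for $u\in\mathbb Z$. The chain can leave to $q$ only when $u=0$, and then it returns to $(q,x)$. It can leave to $q'$ exactly when $x=Au+r$, and then it arrives at $(q',Bu+r')$.

Suppose it enters from $(q',x)$. The attainable values are $(Au,\,x-Bu)$ at $\rho_2$ and $(Au+r,\,x-Bu-r')$ at $\rho_1$. So the chain either returns to $(q',x)$ or applies $\rho$ backwards.

Thus $\gamma_k=(q_0,2^k)$ has the required property. ∎

**Lemma 2.3.** *For each counter automaton there are an exchange system and a computable map $\gamma\mapsto z(\gamma)$ such that $\gamma$ is connected to $\gamma'$ if and only if $z(\gamma)\sim z(\gamma')$.*

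*Proof.* First subdivide each transition $q\to q'$, acting on $c_\ell$ say. Introduce a new control state $u$, *assigned to* $\ell$. Replace the transition by $q\to u$ with the old label and $q'\to u$ with the label "add $0$ to $c_\ell$". This preserves connectedness between the old configurations. Every transition now goes from an old state to a new state, and acts on the counter to which that new state is assigned.

Name the control states by distinct integers. For a transition $\tau:q\to q'$ acting on $c_\ell$, put $\alpha=q-q'$. Let $\beta$ be the amount added, with $\beta=0$ for a test.

Take a control slot $O$, a slot $K_\ell$ for each counter, a slot $\Omega$, and three slots $\tau_1,\tau_2,\tau_3$ for each transition $\tau$. Give each slot a number $h$ and an offset $\eta$:

| slot | $O,\ K_\ell$ | $\tau_1$ | $\tau_2$ | $\tau_3$ | $\Omega$ |
|---|---|---|---|---|---|
| $h$ | 0 | 0 | 2 | 0 for a test, 4 otherwise | 0 |
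| $\eta$ | 0 | 1 | 0 | 1 | 1 |

Set
$$D_{O\tau_1}=D_{\tau_1\tau_2}=\mathbb Z(1,4\alpha),\qquad D_{\tau_2\tau_3}=D_{\tau_3K_\ell}=\mathbb Z(1,4\beta),\qquad D_{\tau_2\Omega}=\mathbb Z(0,4).$$
All other subgroups are zero.

Call a state *legal* if $z_i=(t_i,\,4x_i+\eta_i)$ with integers $x_i$, where:

- $t_i=1$ at exactly one slot, called the *pointer*, this slot is not $\Omega$, and $t_i=0$ elsewhere;
- $x_{\tau_1}=q'+t_{\tau_1}\alpha$ and $x_{\tau_3}=t_{\tau_3}\beta$ for every transition $\tau:q\to q'$.

Slots with $D_{ij}\neq0$ have different offsets, so the integer $\nu$ in (1) is odd for them. The nontrivial exchanges from a legal state are therefore the following.

- Any amount is transferred between $x_{\tau_2}$ and $x_\Omega$, when the pointer is not at $\tau_2$.
- The pointer moves from $i$ to $j$, where $D_{ij}=\mathbb Z(1,4\lambda)$, and $\lambda$ is transferred from $x_i$ to $x_j$. Here $\nu=4(x_i-\lambda-x_j)\pm1$. The move is always allowed if $h_i\ne h_j$. If $h_i=h_j$, it is allowed exactly when $x_i-\lambda=x_j$.

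These exchanges preserve legality. Up to reversal, each pointer move is a step along a path
$$O\to\tau_1\to\tau_2\to\tau_3\to K_\ell.$$
The first step requires $x_O=q$ and changes $x_O$ to $q'$. The last step adds $\beta$ to $x_{K_\ell}$, and requires $x_{K_\ell}=0$ if $\tau$ is a test. There are no other restrictions.

Define $z(q,c)$ to be the legal state with $x_O=q$, $x_{K_\ell}=c_\ell$, all $x_{\tau_2}=0$, and $x_\Omega$ chosen so that $\sum x_i=0$. Its pointer is at $O$ if $q$ is old, and at $K_\ell$ if $q$ is new and assigned to $\ell$. A transition $\tau$ is simulated by moving the pointer along its path and then emptying $x_{\tau_2}$ into $x_\Omega$. So connected configurations give equivalent states.

For the converse, define the *reading* of a legal state. Put $c=(x_{K_\ell})_\ell$, and let $\mathbf e_\ell$ denote the $\ell$-th unit vector.

- If the pointer is at $O$ or at a counter slot, the reading is $(x_O,c)$.
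- If it is at $\tau_1$, $\tau_2$ or $\tau_3$, where $\tau:q\to q'$, the reading is $(q,c)$ when $x_O=q'$, and $(x_O,\,c+\beta\mathbf e_\ell)$ otherwise.

Up to reversal, the only exchange that changes the reading is a step $\tau_3\to K_\ell$ with $x_O=q'$. That step changes the reading by a valid application of $\tau$. The reading of $z(\gamma)$ is $\gamma$. Hence $z(\gamma)\sim z(\gamma')$ implies that $\gamma$ and $\gamma'$ are connected. ∎

## 3. The groups

Fix an exchange system, and put $D_{ii}=\mathbb Z^2$. Let $T=\mathbb Z^{n+1}$, with basis $\varepsilon_0,\dots,\varepsilon_n$. Identify $\mathbb Z^2$ with $\mathbb Z\varepsilon_0+\mathbb Z\varepsilon_1$, and put
$$W=\mathbb Z\varepsilon_1+\dots+\mathbb Z\varepsilon_n .$$
For a set of primes $A$, let $M_A$ be the multiplicative monoid it generates.

### 3.1. A monoid action

Choose pairwise disjoint finite sets of primes
$$J_{ij}=J_{ji}\quad(1\le i\le j\le n),\qquad \{r_1,\dots,r_n\},\qquad I,$$
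with union $S$, and put $M=M_S$. Choose them large enough that there is a monoid homomorphism $\varphi:M\to(T,+)$ with
$$\varphi(M_{J_{ij}})=D_{ij},\qquad \varphi(r_i)=h_i\varepsilon_2,\qquad \varphi(M_I)=T .$$
This is possible because a finitely generated abelian group is finitely generated as a monoid. Put $J_i=\bigcup_jJ_{ij}$ and $J=\bigcup_iJ_i$. Then $J_i\cap J_j=J_{ij}$ for $i\ne j$.

Define disjoint sets and their union:
$$C_i=\mathbb Z^2\times M_{J\setminus J_i},\qquad Y=C_1\sqcup\dots\sqcup C_n\sqcup T .$$
Let $R_i=\mathbb Z^2\times\{1\}\subset C_i$. We regard the entry $z_i$ of a state as a point of $R_i$.

Define $\psi:Y\to T$ to be the identity on $T$, and $\psi(s,\mu)=s+\varphi(\mu)+h_i\varepsilon_2$ on $C_i$. A prime $p\in S$ acts on $y\in Y$ by
$$y\cdot p=\begin{cases}(s+\varphi(p),\,\mu)\in C_i& \text{if } y=(s,\mu)\in C_i,\ p\in J_i,\\ (s,\,\mu p)\in C_i& \text{if } y=(s,\mu)\in C_i,\ p\in J\setminus J_i,\\ \psi(y)+\varphi(p)\in T&\text{otherwise.}\end{cases}$$
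These maps commute, so $M$ acts on $Y$, and $\psi(ym)=\psi(y)+\varphi(m)$. For every $y\in R_i$ we have $yM=C_i\sqcup T$.

Define a surjection $\kappa:M\to M_J\sqcup Y$ as follows. For $m\in M_J$, put $\kappa(m)=m$ and $\kappa(r_im)=0_i\cdot m$, where $0_i$ is the origin of $R_i$. For every other element $m$ of $M$, put $\kappa(m)=\varphi(m)\in T$.

Each element of $M_J$ is alone in its fibre, and $\kappa(mm')=\kappa(m)m'$ whenever $m\notin M_J$. So the fibres of $\kappa$ form a congruence on $M$. It is nontrivial, since $\varphi$ is not injective on $M_I\setminus\{1\}$. By Rédei's theorem it is generated by finitely many pairs of distinct elements of $M\setminus M_J$. Let $\Lambda$ be the one-vertex labelled graph with one loop for each of these pairs.

### 3.2. The graph $\Gamma(z)$

Choose a prime $\zeta\notin S$. For $y,y'\in Y$, a *moving edge* $(y,y')$ is a loop with labels $\zeta m$ and $\zeta m'$, where $\kappa(m)=y$ and $\kappa(m')=y'$.

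For a state $z$ and a basis $w=(w_1,\dots,w_n)$ of $W$, let $\Gamma(z,w)$ be $\Lambda$ together with the moving edges
$$e_i=(z_i,\ \psi(z_i)+w_i),\qquad i=1,\dots,n,$$
whose second ends lie in $T$. Put $\Gamma(z)=\Gamma(z,(\varepsilon_1,\dots,\varepsilon_n))$, and let $G(z)$ be its group. The graph $\Lambda$ is fixed and $\kappa$ is computable, so labels for $\Gamma(z)$ can be computed from $z$.

Recall the *slide* move. Given relations $ta^mt^{-1}=a^{m'}$ and $sa^{mk}s^{-1}=a^l$ with distinct stable letters, replacing $s$ by $st^{-1}$ changes the label $mk$ to $m'k$. This is an isomorphism fixing $a$. So is reversing an edge, which inverts its stable letter.

Slides over $\Lambda$ change $\zeta m$ into any $\zeta m'$ with $\kappa(m')=\kappa(m)$. Thus the choice of labels for a moving edge does not affect the group. Moreover, if $(y,y')$ is a moving edge and $m\in M$, then an end $ym$ of another moving edge can be slid to $y'm$. We call $(ym,y'm)$ the *translate* of $(y,y')$ by $m$.

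**Proposition 3.1.** *If $z\sim z'$, there is an isomorphism $G(z)\to G(z')$ fixing $a$.*

*Proof.* For every $t\in T$, the pair $(t,t+w_i)$ is a translate of $e_i$. So slides can replace $w_j$ by $w_j\pm w_i$ for $j\neq i$. Elementary matrices generate $SL_n(\mathbb Z)$. Hence $\Gamma(z)$ is related by slides to $\Gamma(z,w)$ for every basis $w$ of determinant $1$.

Let $z'$ come from $z$ by the exchange (1). Put $x=z_i-d\in R_i$ and $y=z_j+d\in R_j$. The vector
$$u=\psi(x)-\psi(z_j)=\nu\varepsilon_1+(h_i-h_j)\varepsilon_2$$
is primitive in $W$. As $n\ge2$, there is a basis $w$ of determinant $1$ with $w_j-w_i=u$. Choose $\mu,\mu'\in M_{J_{ij}}$ with $\varphi(\mu)=d$ and $\varphi(\mu')=-d$. Perform three slides on $\Gamma(z,w)$.

1. The translate of $e_i$ by $\mu'$ is $(x,\psi(x)+w_i)$, and $\psi(x)+w_i=\psi(z_j)+w_j$. Slide the second end of $e_j$ to obtain $e_j=(z_j,x)$.
2. The translate of this edge by $\mu$ is $(y,z_i)$. Slide the first end of $e_i$ to obtain $e_i=(y,\psi(z_i)+w_i)=(y,\psi(y)+w_j)$.
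3. The translate of this edge by $\mu'$ is $(z_j,\psi(z_j)+w_j)$. Slide the first end of $e_j$ to obtain $e_j=(\psi(x)+w_i,\,x)$.

After reversing $e_j$ and interchanging the names of the two edges, we have $\Gamma(z',w)$. ∎

## 4. Isomorphic groups have equivalent states

We must now control arbitrary collapses and expansions. These may introduce any number of new vertices and new primes.

### 4.1. Graphs over a set

Let $\mathcal M$ be $M$, $M_J$, or the multiplicative monoid $\mathbb N_+$ of positive integers. Let $Z$ be a set on which $\mathcal M$ acts.

A *graph over $Z$* consists of a finite set $V$ of *free vertices* and a finite family of edges. Each edge has two ends in the $\mathcal M$-set of *points*
$$Z\sqcup(V\times\mathcal M).$$
The *translates* of an edge $(b,b')$ are the pairs $(bm,b'm)$ with $m\in\mathcal M$. Two points are *linked* if they are equivalent under the equivalence relation generated by all translates of edges. We do not distinguish graphs that differ only in the names of free vertices and edges or in edge orientations.

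A *collapse* applies to an edge with ends $(v,1)$ and $b\notin\{v\}\times\mathcal M$. It deletes this edge and $v$, and substitutes $(v,m)\mapsto bm$ in all remaining ends. The substitution is an equivariant retraction of the point set. Its fibres are the classes generated by the translates of the collapsed edge. It therefore induces an equivariant bijection between the sets of link classes. An *expansion* is the inverse of a collapse.

After taking absolute values, a labelled graph $\Gamma$ is a graph over $\emptyset$ for the monoid $\mathbb N_+$, with the same notion of collapse. Write $X(\Gamma)$ for its $\mathbb N_+$-set of link classes.

Let $\Theta(z)$ be the graph over the $M$-set $Y$ with no free vertices and with edges $(z_i,\psi(z_i)+\varepsilon_i)$.

**Lemma 4.1.** *If $G(z)\cong G(z')$, then $\Theta(z)$ and $\Theta(z')$ are related by collapses and expansions of graphs over $Y$.*

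*Proof.* The groups map onto a nonabelian free group, so Forester's theorem applies. Taking absolute values, we get a sequence
$$\Gamma(z)=\Gamma_0,\ \Gamma_1,\ \dots,\ \Gamma_k=\Gamma(z')$$
of collapses and expansions. Use it to identify every $X(\Gamma_s)$ with $X=X(\Gamma_0)$, which is a quotient of $\mathbb N_+$.

Integers linked in $\Gamma_0$ have the same part coprime to $S$. Also, either both or neither have a prime factor in $S\setminus J$. Hence the disjoint sets
$$M\cup\zeta M_J\qquad\text{and}\qquad\zeta(M\setminus M_J)$$
are unions of link classes. Call their images $L$ and $Q$ in $X$. For $x\in X$ and $m\in\mathbb N_+$:
$$xm\in L\Rightarrow x\in L;\qquad xm\in Q\Rightarrow x\in L\cup Q;\qquad \text{if }x\in Q,\text{ then }\ xm\in Q\iff m\in M. \tag{2}$$

The *position* of a vertex $v$ of $\Gamma_s$ is the class of $(v,1)$ in $X$. The position of an edge is the common class of its ends. By (2), the vertices and edges with position in $L$ form a subgraph $\Lambda_s$, possibly disconnected. Let $Y_s$ be the preimage of $Q$ under the natural map $X(\Lambda_s)\to X$. It is an $M$-set.

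Define a graph $\Theta_s$ over $Y_s$. Its free vertices and edges are the vertices and edges of $\Gamma_s$ with position in $Q$. Let $(v,m)$ be an end of such an edge. By (2), either $v$ has position in $Q$ and $m\in M$, or $v$ lies in $\Lambda_s$ and $(v,m)$ determines a point of $Y_s$. This specifies the ends in $\Theta_s$.

In a collapse between consecutive graphs, the deleted vertex and edge have the same position. There are three cases.

- The position is in $L$. Then $\Lambda_s$ undergoes a collapse. The induced bijection of link classes identifies the two sets $Y_s$ and the two graphs $\Theta_s$.
- The position is in $Q$. Then $\Lambda_s$ is unchanged and $\Theta_s$ undergoes a collapse.
- The position is outside $L\cup Q$. By (2), no edge with position in $L\cup Q$ meets the deleted vertex. So neither $\Lambda_s$ nor $\Theta_s$ changes.

At the start, $\Lambda_0=\Lambda$. The map $\zeta m\mapsto\kappa(m)$ identifies $Y_0$ with $Y$ and $\Theta_0$ with $\Theta(z)$.

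It remains to check the identifications at the end. In a one-vertex graph with no label $1$, the class of $1$ is the only class not of the form $xm$ with $m>1$. So the equivariant bijection $X(\Gamma_0)\to X(\Gamma_k)$ preserves the class of $1$. It therefore sends the class of each integer to the class of the same integer. Thus $\Lambda_k=\Lambda$, and the moving edges of $\Gamma(z')$ have positions in $Q$. For the same reason, the composite bijection $X(\Lambda_0)\to X(\Lambda_k)$ is the identity of $X(\Lambda)$. Hence $\Theta_k=\Theta(z')$. ∎

### 4.2. The primitivity constraint

Let $\Theta$ be a graph over $Y$. Extend $\psi$ to all its points by $\psi(v,m)=\varphi(m)$. For an edge $e$ oriented from $b$ to $b'$, put
$$\delta(e)=\psi(b')-\psi(b)\in T,$$
and extend $\delta$ additively to paths and cycles. Let $\Delta(\Theta)$ be the ordinary finite graph with vertex set $V\sqcup\{o\}$, obtained by sending $Y$ to $o$ and $(v,m)$ to $v$.

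The graph $\Theta(z)$ has two properties.

**(a)** Every point is linked to a point of $T$.

**(b)** The map $\delta$ restricts to an isomorphism $H_1(\Delta(\Theta);\mathbb Z)\to W$.

Both are preserved by collapses and expansions. This is clear for (a). For (b), collapsing $((v,1),b)$ contracts a non-loop edge of $\Delta$ and adds $\psi(b)$ to the $\psi$-value of every end at $v$. This changes $\delta$ by a coboundary and makes it vanish on the contracted edge. So $\delta$ is unchanged on cycles, and also on paths whose endpoints differ from $v$.

Now let
$$Y_*=C_1\sqcup\dots\sqcup C_n\sqcup\{*\},$$
an $M_J$-set in which $*$ is fixed. The *shadow* of $\Theta$ is the graph over $Y_*$, for the monoid $M_J$, obtained by replacing every point of $T$ and of $V\times(M\setminus M_J)$ by $*$.

This replacement is $M_J$-equivariant, and it sends $bm$ to $*$ whenever $m\notin M_J$. Consequently it sends linked points to linked points, and it takes collapses to collapses. The shadow of $\Theta(z)$ is the *star* $\Sigma(z)$, whose edges are $(z_1,*),\dots,(z_n,*)$.

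For a graph $\Sigma$ over $Y_*$, let $U(\Sigma)$ be the ordinary graph with vertex set $V\sqcup\{1,\dots,n,*\}$, obtained by sending $C_i$ to $i$ and $(v,m)$ to $v$. A *connector* is an embedded path in $U(\Sigma)$, up to reversal, that joins two distinct slots and avoids $*$. The formula for $\delta$ makes sense on a connector, up to sign.

Call $\Sigma$ *admissible* if:

**(A1)** $U(\Sigma)$ is a tree;

**(A2)** every point is linked to $*$;

**(A3)** there is at most one connector, and if there is one, its $\delta$-value is a primitive vector of $W$.

**Lemma 4.2.** *The shadow $\Sigma$ of a graph $\Theta$ satisfying (a) and (b) is admissible. A collapse of an admissible graph is admissible.*

*Proof.* Property (a) gives (A2), and shows that $\Delta(\Theta)$ and $U(\Sigma)$ are connected. By (b), there are $|V|+n$ edges. Since $U(\Sigma)$ has $|V|+n+1$ vertices, it is a tree.

A connector gives a nonzero cycle in $\Delta(\Theta)$ with all coefficients in $\{0,\pm1\}$. Such a cycle is primitive in $H_1$, so by (b) its $\delta$-value is primitive in $W$.

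We have $\varphi(M_J)\subset\mathbb Z^2$, and all the $h_i$ are even. So this value lies in
$$W\cap(\mathbb Z^2+2\mathbb Z\varepsilon_2)=\mathbb Z\varepsilon_1+2\mathbb Z\varepsilon_2 .$$
Being primitive, it is congruent to $\varepsilon_1$ modulo $2W$. By (b), any two connectors therefore give the same cycle modulo $2$. They have the same edge set, so they coincide. This proves (A3).

A collapse clearly preserves (A1) and (A2). A connector after the collapse is the image of the path between the same two slots before the collapse. That path avoids $*$, and it has the same $\delta$-value by the computation used for (b). So (A3) is preserved as well. ∎

### 4.3. Removing the free vertices

Call a graph *basic* if it is admissible and has no free vertices. Two basic graphs are *adjacent* if both are collapses of one admissible graph with a single free vertex. Let $\approx$ be the equivalence relation generated by adjacency.

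**Lemma 4.3.** *Every admissible graph can be collapsed to a basic graph, and the result is unique up to $\approx$.*

*Proof.* Let $v$ be any free vertex. By (A2), the point $(v,1)$ is an end of a translate of some edge. The translating element must be $1$, so $(v,1)$ is an end of the edge itself. By (A1), this edge is not a loop. Thus any chosen free vertex can be removed by a collapse. With Lemma 4.2 this proves existence.

We prove uniqueness by induction on $|V|$. For $|V|\le1$ it holds by definition. Let $|V|\ge2$. By induction, each choice of a first collapse determines a $\approx$-class.

Consider two first collapses that remove different vertices $v$ and $v'$. If they use the same edge, that edge is $((v,1),(v',1))$, and the results agree up to renaming a vertex.

If they use different edges, each can be followed by the other, because $U$ remains a tree. The two composite substitutions are retractions onto the same set. They have the same fibres, namely the classes generated by the translates of the two edges. So they are equal, and the two first collapses again determine the same class.

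Finally, two first collapses that remove the same vertex can each be compared with a collapse that removes a different vertex. ∎

Lemmas 4.1, 4.2 and 4.3 together give
$$G(z)\cong G(z')\ \Longrightarrow\ \Sigma(z)\approx\Sigma(z'). \tag{3}$$

### 4.4. Reading off the exchanges

In a basic graph, call an edge *inner* if neither end is $*$. By (A1) an inner edge is a connector, so there is at most one.

By (A2), each point of $R_i$ is a translate of an end of an edge. Only points of $R_i$ have translates in $R_i$. So every $R_i$ contains an end. It follows from (A1) that a basic graph with no inner edge is a star $\Sigma(z)$.

We say that $\Sigma(z)$ *represents* $z$, and no other state. A basic graph with an inner edge *represents* $z$ if, for some $i\ne j$, its edges are
$$(z_l,*)\ \ (l\neq i,j),\qquad f=(z_j,x),\qquad g=(y,*), \tag{4}$$
where $x\in C_i$, and $y$ is linked to $z_i$ using translates of $f$ alone. In particular $y\in C_i\cup C_j$.

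**Lemma 4.4.** *Let $\Sigma$ and $\Sigma'$ be adjacent basic graphs. If $\Sigma$ represents $z$, then $\Sigma'$ represents $z$ or a state obtained from $z$ by one exchange.*

*Proof.* We may assume $\Sigma\ne\Sigma'$. They arise from a common admissible graph by collapsing distinct edges $((v,1),b)$ and $((v,1),b')$ respectively. So both contain an edge $e=(b,b')$. The graph $\Sigma'$ comes from $\Sigma$ by moving some ends of other edges, each from a point $bm$ to the point $b'm$.

At least one end moves. By (A1), no edge has both ends moved, and $b,b'$ are not both $*$.

*Case 1: neither $b$ nor $b'$ is $*$.* Then $\Sigma$ has the form (4) with $e=f$. The only end of another edge in $C_i\cup C_j$ is $y$. It moves across a translate of $f$, so $\Sigma'$ still represents $z$.

*Case 2: $b=*$.* Consider an edge with a moved end. That end is $*$ in $\Sigma$, so its other end is not $*$. The edge is therefore inner in $\Sigma'$. An inner edge of $\Sigma$ would also remain inner in $\Sigma'$.

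Since $\Sigma'$ has at most one inner edge, exactly one end moves and $\Sigma=\Sigma(z)$. Thus $b'=z_i$ for some $i$, and the new inner edge is $(z_j,z_im)$ with $j\ne i$. So $\Sigma'$ represents $z$, with $y=z_i$.

*Case 3: $b'=*$.* Apply the counting argument of Case 2 with the two graphs interchanged. It shows that $\Sigma'$ is a star $\Sigma(z')$, that $\Sigma$ has an inner edge, and that exactly one end of this edge moves to $*$. Write $\Sigma$ in the form (4). Then $e=g$, and the end of $f$ that moves lies in the same set $C_l$ as $y$.

Define $\Phi:C_i\sqcup C_j\to T$ by
$$\Phi=\psi-\psi(x)\ \text{ on }C_i,\qquad \Phi=\psi-\psi(z_j)\ \text{ on }C_j .$$
For all $m\in M_J$ we have $\Phi(xm)=\varphi(m)=\Phi(z_jm)$. Hence $\Phi(y)=\Phi(z_i)$.

Suppose first that $y\in C_i$. Then $z'_j=z_j$ and $z_i'=y\in R_i$. Since $\Phi$ is injective on $R_i$, we get $y=z_i$, and so $z'=z$.

Suppose instead that $y\in C_j$. Then $z_i'=x\in R_i$ and $z'_j=y\in R_j$. The equation $\Phi(y)=\Phi(z_i)$ says that
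$$d:=z_i-x=y-z_j\quad\text{in }\mathbb Z^2 .$$

We show that $d\in D_{ij}$. Define a homomorphism $\chi:M_J\to\mathbb Z^2/D_{ij}$ by $\chi(p)=\varphi(p)+D_{ij}$ for $p\in J_i$, and $\chi(p)=0$ for $p\in J\setminus J_i$. Since $J_i\cap J_j=J_{ij}$, it vanishes on $J_j$. Define $\Phi':C_i\sqcup C_j\to\mathbb Z^2/D_{ij}$ by
$$\Phi'(s,\mu)=s-x+D_{ij}\ \text{ on }C_i,\qquad \Phi'(s,\mu)=\chi(\mu)\ \text{ on }C_j .$$
For all $m\in M_J$ we have $\Phi'(xm)=\chi(m)=\Phi'(z_jm)$. Therefore
$$d+D_{ij}=\Phi'(z_i)=\Phi'(y)=\chi(1)=0 .$$

Finally, by (A3) the vector
$$\delta(f)=\psi(x)-\psi(z_j)=(z_i-d-z_j)+(h_i-h_j)\varepsilon_2$$
is primitive in $W$. This says exactly that $z_i-d-z_j=(0,\nu)$ with $\gcd(\nu,h_i-h_j)=1$. So (1) holds, and $z'$ is obtained from $z$ by an exchange. ∎

**Proof of Theorem 2.1.** Proposition 3.1 gives one direction. If $G(z)\cong G(z')$, then by (3) and Lemma 4.4 the star $\Sigma(z')$ represents a state equivalent to $z$. It represents only $z'$. Hence $z\sim z'$. ∎

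## 5. Proofs of the main results

**Proof of Theorem A.** Apply Lemma 2.2, Lemma 2.3 and Theorem 2.1 in turn, and put $G_k=G(z(\gamma_k))$. The exchange system depends only on $E$. So the number of edges and the finite set of primes do not depend on $k$. ∎

**Proof of Corollary B.** For (1), take a noncomputable c.e. set $A$ containing $0$. Let $E$ have $A$ as one class and singletons as its other classes. Then $G_k\cong G_0$ if and only if $k\in A$.

For (2), number the finite presentations effectively. Isomorphism of the presented groups is a c.e. equivalence relation, by enumeration of Tietze transformations. Apply Theorem A to it. ∎

For Theorem C we use Alonso's recognition theorem [A, Theorem 1.1].

> Let a QBS graph be reduced, with all edge labels greater than $1$. Suppose each GBS component is reduced and its Bass–Serre tree is neither a point nor a line. Then the graph is a Rips–Sela JSJ decomposition.

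In such a decomposition, every vertex group that is not quadratically hanging is elliptic in every splitting over infinite cyclic groups.

**Proof of Theorem C.** Let $F$ be the fundamental group of the compact orientable surface of genus $g$ with one boundary component, and let $c$ be the boundary element. Choose a prime $\xi\notin S\cup\{\zeta\}$, and put
$$H(z)=G(z)*_{a^\xi=c^\xi}F .$$
Its defining graph is $\Gamma(z)$ with one surface vertex attached. This graph satisfies Alonso's hypotheses, so it is a Rips–Sela JSJ decomposition. By Lemmas 2.2 and 2.3, it suffices to prove that $H(z)\cong H(z')$ if and only if $z\sim z'$.

If $z\sim z'$, the isomorphism of Proposition 3.1 fixes $a$, so it extends to $H(z)\to H(z')$.

Conversely, let $\theta:H(z)\to H(z')$ be an isomorphism. Put
$$K(z)=G(z)*_{a^\xi=c^\xi}\langle c\rangle,\qquad\text{so that}\qquad H(z)=K(z)*_{\langle c\rangle}F .$$
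The group $K(z)$ is a noncyclic GBS group. It commensurates $\langle a\rangle$, so it is not free.

Consider the Bass–Serre tree of $H(z')=K(z')*_{\langle c\rangle}F$. Since $\langle c\rangle$ is malnormal in $F$, a nontrivial element fixes at most one vertex of type $K$. By Alonso's theorem, $\theta(a)$ is elliptic in this tree.

Suppose no nontrivial power of $\theta(a)$ fixes a vertex of type $K$. Then all nontrivial powers have the same unique fixed vertex, of type $F$. The commensurator of $\langle\theta(a)\rangle$ fixes that vertex. This embeds $K(z)$ in the free group $F$, which is impossible.

So some nontrivial power of $\theta(a)$ fixes a vertex of type $K$. By uniqueness of that vertex, the commensurator fixes it. Hence $\theta(K(z))$ lies in a conjugate of $K(z')$. The same argument applies to $\theta^{-1}$. Distinct vertices of type $K$ have trivially intersecting stabilizers, so the inclusion is an equality. Thus $K(z)\cong K(z')$.

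The labelled graph of $K(z)$ is $\Gamma(z)$, with vertex $v_a$, together with a new vertex $v_c$ and an edge labelled $(\xi,\xi)$. We check that the proof of Lemma 4.1 applies to these graphs.

Define $L$ and $Q$ by the same sets of integers at $v_a$. Those integers are coprime to $\xi$, so they meet no translate of the new edge. Hence (2) still holds, and the new vertex and edge have positions outside $L\cup Q$.

There are now two link classes not of the form $xm$ with $m>1$: those of $(v_a,1)$ and $(v_c,1)$. The map $m\mapsto xm$ is injective on $M$ for the second class. It is not injective for the first, because of the edges of $\Lambda$. So the equivariant identification at the end of the sequence still preserves the class of $(v_a,1)$. The rest of the proof is unchanged.

Therefore $\Theta(z)$ and $\Theta(z')$ are related by collapses and expansions. Lemmas 4.2, 4.3 and 4.4 give $z\sim z'$. ∎
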